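\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\begin{center}
SEQUENTIAL TESTS OF MONOTONE GRAPH PROPERTIES:\\
A LOWER BOUND FOR THE SAMPLE NUMBER WITH EXPONENT GREATER THAN 4/3
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{7mm}

\hspace{2mm}\begin{minipage}{120mm} \small \hspace{3mm}
Let an unknown graph on $n$ vertices be observed sequentially, one pair of vertices at a time, in order to decide whether it has a given non-trivial monotone property. We prove that every randomized procedure with error probability at most $1/3$ needs $\Omega(n^{4/3+1/100})$ observations. As far as we know, this is the first improvement of the exponent $4/3$ obtained by Hajnal \cite{hajnal} for the randomized Aanderaa--Karp--Rosenberg problem. The conjectured exponent $2$ is not reached.
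\end{minipage}\vspace{5mm}\\

\hspace{2mm}\begin{minipage}{120mm} \small \hspace{3mm} {\em Keywords}: sequential test, randomized decision tree, monotone graph property, power function, informational inequality, noise sensitivity.
\end{minipage}\vspace{5mm}

{\bf 1. Introduction.}
Let $x$ be an unknown graph on the vertices $1,\dots,n$. We identify it with a point of $\{0,1\}^{\mathscr E}$, where $\mathscr E$ is the set of all $N=\binom n2$ pairs of vertices. A {\em monotone graph property} is a non-constant, non-decreasing function $f:\{0,1\}^{\mathscr E}\to\{0,1\}$ which is invariant under permutations of the vertices. We ask how many coordinates of $x$ have to be observed to decide between $f(x)=0$ and $f(x)=1$.

A {\em sequential test} of length $T$ (a randomized decision tree) uses an auxiliary random element $\omega$ and observes $x$ at distinct pairs $e_1,\dots,e_T$. The pair $e_t$ is a function of $\omega$ and $x_{e_1},\dots,x_{e_{t-1}}$. After the last observation the test takes a decision $h\in\{0,1\}$, which is a function of $\omega$ and of all the observations. The {\em randomized complexity} $R(f)$ is the least length of a test such that, for every $x$, the probability of $h\ne f(x)$ is at most $1/3$.

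Without randomization, $\Omega(n^2)$ observations are necessary for every monotone graph property \cite{rv}. A conjecture attributed to Yao and to Karp says that the same is true of the average sample number of randomized tests which never err. The successive lower bounds were of order $n(\ln n)^{1/12}$ \cite{yao}, $n^{5/4}$ \cite{king}, $n^{4/3}$ \cite{hajnal} and $n^{4/3}(\ln n)^{1/3}$ \cite{ck}. The last one is the best general bound known to us. Larger exponents are known when the threshold probability of the property is polynomially close to $0$ or $1$ (see \cite{fkw}, \cite{osss}).

Our purpose is to answer the question whether the exponent $4/3$ can be exceeded for all monotone graph properties. We prove that
\begin{equation}\label{main}
R(f)\ge c\,n^{4/3+1/100}
\end{equation}
with an absolute constant $c>0$, and that a bound of the same order holds for the average sample number of tests which never err. The conjecture itself remains open.

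The method starts from the informational approach of A.~Novikov and P.~Novikov \cite{nn}. They bound the derivative of the power function of a sequential test by the information contained in its observations, and they add up this information step by step by Wald's identity. We use their inequality directly in Section 3. In Section 4 we carry out the same step-by-step accounting for a non-linear part of a polynomial statistic, and it is there that the symmetry of graphs gives a gain. The two estimates are joined by a variant, with noise, of the inequality of O'Donnell, Saks, Schramm and Servedio \cite{osss}.
\vspace{5mm}

{\bf 2. Assumptions and notation.}
The tests will be applied to a random graph $X$, independent of $\omega$, whose coordinates are independent Bernoulli variables with parameter $p$. Let
$$Q_t=\{e_1,\dots,e_t\},\quad Q=Q_T,\quad \delta=T/N,\quad \sigma=\sqrt{p(1-p)},$$
and let $\mathscr F_t$ be generated by $\omega,X_{e_1},\dots,X_{e_t}$. Given $\mathscr F_t$, the coordinates outside $Q_t$ are still independent Bernoulli variables with parameter $p$.

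The following conditions will be referred to.\vspace{2mm}

{\sc Assumption 1.} {\sl The test has length $T=\lfloor n^{4/3+1/100}\rfloor$ and is symmetric: for every graph $x$ and every permutation $\pi$ of the vertices, the pairs observed on $\pi x$ are distributed as the images under $\pi$ of the pairs observed on $x$.}\vspace{2mm}

Any test becomes symmetric if the vertices are first relabelled at random. A symmetric test observes each given pair of $X$ with probability $\delta$.\vspace{2mm}

{\sc Assumption 2.} {\sl For every graph $x$ the probability of $h\ne f(x)$ is at most $1/100$.}\vspace{2mm}

We obtain (\ref{main}) by showing that Assumptions 1 and 2 are incompatible for large $n$.\vspace{2mm}

{\sc Assumption 3.} {\sl $n^{-1/30}\le p\le 1/2$.}\vspace{2mm}

Smaller values of $p$ will be treated separately, by the argument of \cite{osss}.

Everywhere $n$ is supposed sufficiently large. The letter $C$ denotes constants which may depend on the fixed numbers $k$ and $\kappa$ appearing below, but not on $n$, $p$, $f$ or the test.

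For a vertex $z$ let $\mathscr E_z$ be the set of pairs containing $z$. We call $X^z=(X_e)_{e\in\mathscr E_z}$ the {\em row} of $z$. Let $D_z$ be the degree of $z$ in $X$, and let $T_z=|Q\cap\mathscr E_z|$. Under Assumption 1, $ET_z=\delta(n-1)\geq 1$. A set of pairs is a {\em star} if it is contained in some $\mathscr E_z$; in particular, the empty set is a star.

Let $\chi_e(x)=(x_e-p)/\sigma$ and $\chi_S=\prod_{e\in S}\chi_e$. The functions $\chi_S$, $S\subset\mathscr E$, form an orthonormal basis. For a function $H=\sum_S\hat H(S)\chi_S$ with values in a Euclidean space, we write
$$\|H\|^2=E|H(X)|^2=\sum_S|\hat H(S)|^2,\qquad \partial_JH=\sum_{S\supset J}\hat H(S)\chi_{S\setminus J},$$
and $\partial_e=\partial_{\{e\}}$. By $\Pi_F$ we denote averaging over the coordinates in $F$, which is the orthogonal projection deleting all terms with $S\cap F\ne\emptyset$. If $H$ has degree at most $m$ and $1/n\le p\le1/2$, then $\chi_e^2\le 1/p$, and the Cauchy--Schwarz inequality gives
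\begin{equation}\label{sup}
|H(x)|^2\le (1+N/p)^m\|H\|^2\le n^{3m}\|H\|^2\quad\mbox{for all }x.
\end{equation}

Finally, let $0<\varepsilon\le1$, and let $Y$ be obtained from $X$ by resampling each coordinate, independently, with probability $\varepsilon$. Applying a test to $Y$ amounts to applying to $X$ another test, which adds the noise to its own observations. We call it the {\em perturbed test}. It satisfies Assumption 1 whenever the original test does. Let $q_e(x)$ and $u_e(x)$ be the probabilities that $e$ is observed on the graph $x$ by the original and by the perturbed test, respectively. Then
\begin{equation}\label{ue}
u_e=\sum_S(1-\varepsilon)^{|S|}\hat q_e(S)\chi_S .
\end{equation}
The function $u_e$ does not depend on $x_e$. Under Assumption 1 we have $Eu_e=\delta$ and $u_{\pi e}(\pi x)=u_e(x)$.
\vspace{5mm}

{\bf 3. The power function and informational inequalities.}
This section contains two inequalities for the pivotal pairs of $f$, one from above and one from below.

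Let $\beta(p)=P(h=1)$ be the power function of the test, and let $\mu(p)=Ef(X)$. Let $I_e(x)=1$ if $e$ is {\em pivotal} for $x$, that is, if changing $x_e$ changes $f(x)$, and let $I_e(x)=0$ otherwise. As $f$ is non-decreasing, the Margulis--Russo formula gives $\dot\mu(p)=\sum_eEI_e$, where the dot denotes the derivative in $p$.

\begin{lemma}\label{info}
For every test of length $T$ and every $p\in(0,1)$
$$\dot\beta(p)^2\le\beta(p)(1-\beta(p))\,T/\sigma^2 .$$
\end{lemma}

{ P r o o f.} Differentiating the probability of each sequence of observations, for fixed $\omega$, we get
$$\dot\beta(p)=\sigma^{-1}E\,(h-\beta(p))\sum_{t=1}^T\chi_{e_t}(X).$$
The summands are martingale differences with variance $1$. It remains to apply the Cauchy--Schwarz inequality. $\Box$

\begin{remark}\rm
This is the inequality of Theorem 1 and Remark 1 in \cite{nn}, for Bernoulli observations. For decision trees it is due to O'Donnell and Servedio \cite{os}.
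\end{remark}

\begin{corollary}\label{window}
Under Assumption 2 there exists $p\in(0,1)$ such that
\begin{equation}\label{goodp}
1/3\le\mu(p)\le2/3\quad\mbox{and}\quad \sum_eEI_e\le\sqrt T/\sigma .
\end{equation}
\end{corollary}

{ P r o o f.} Let $\mu(p_1)=1/3$ and $\mu(p_2)=2/3$. Since $|\beta-\mu|\le1/100$, the integral of $\dot\mu-2\dot\beta$ over $[p_1,p_2]$ is negative. Hence, at some point of this interval, $\dot\mu\le2\dot\beta\le\sqrt T/\sigma$. $\Box$

The next lemma is the inequality of Schramm and Steif \cite{ss}. We include its short proof, because we need it for a general $p$ and a randomized decision.

\begin{lemma}\label{level}
Let Assumption 1 hold, let $k\ge1$, and let $h_k$ be the homogeneous part of degree $k$ of the function $E(h\,|\,X=x)$. Then $\|h_k\|^2\le k\delta$.
\end{lemma}

{ P r o o f.} Substituting the observations into $h_k$ does not change the coefficients of those $\chi_S$ for which $|S|=k$ and $S\cap Q=\emptyset$. So
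$$E\,{\rm Var}(h_k\,|\,\mathscr F_T)\ge\sum_S\hat h_k(S)^2P(S\cap Q=\emptyset)\ge(1-k\delta)\|h_k\|^2,$$
that is, $E\big(E(h_k|\mathscr F_T)\big)^2\le k\delta\|h_k\|^2$. Therefore
$\|h_k\|^2=E\,hE(h_k|\mathscr F_T)\le\sqrt{k\delta}\,\|h_k\|$. $\Box$

\begin{theorem}\label{hybrid}
Let Assumptions 1 and 2 hold, let $1/3\le\mu(p)\le2/3$, and let $20\sqrt\delta\le\varepsilon\le1$. Then
\begin{equation}\label{noisy}
\sigma^2\varepsilon\sum_eE\,I_e(X)u_e(X)\ge1/8 .
\end{equation}
\end{theorem}

{ P r o o f.} Apply the test to $Y$, and let $\mathscr G_t$ be generated by its auxiliary element and by $Y_{e_1},\dots,Y_{e_t}$. Let $Z^t$ be the graph which agrees with $X$ on $Q_t$ and with $Y$ elsewhere, so that $Z^0=Y$. Given $\mathscr G_t$, the graphs $Z^t$ and $X$ have the same distribution. Indeed, they agree on $Q_t$, and outside $Q_t$ both consist of independent Bernoulli variables, independent of the coordinates in $Q_t$.

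The graphs $Z^{t-1}$ and $Z^t$ can differ only at $e_t$. Given $\mathscr G_{t-1}$, the pair $(X_{e_t},Y_{e_t})$ is independent of the other coordinates of $Z^{t-1}$, and its entries differ with probability $2\sigma^2\varepsilon$. Hence
$$P\big(f(Z^{t-1})\ne f(Z^t)\big)=2\sigma^2\varepsilon\,EI_{e_t}(Z^{t-1})=2\sigma^2\varepsilon\,EI_{e_t}(X).$$
Summing over $t$ and using Assumption 2, we obtain
\begin{equation}\label{tele}
2\sigma^2\varepsilon\sum_eEI_eu_e\ge P\big(f(Y)\ne f(Z^T)\big)\ge P\big(h\ne f(Z^T)\big)-\frac1{100}.
\end{equation}
Because $h$ is $\mathscr G_T$-measurable,
$$P\big(h\ne f(Z^T)\big)=P\big(h\ne f(X)\big)=\beta(1-\mu)+\mu(1-\beta)-2\,{\rm Cov}(h,f(X)).$$
The sum of the first two terms is at least $1/3$. Since ${\rm Var}f(X)\le1/4$, Lemma \ref{level} gives
$$2\,{\rm Cov}(h,f(X))\le\Big(\sum_{k\ge1}(1-\varepsilon)^{2k}k\delta\Big)^{1/2}\le\frac{\sqrt\delta}{\varepsilon}\le\frac1{20}.$$
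Thus the right-hand side of (\ref{tele}) exceeds $1/4$. $\Box$

\begin{remark}\rm
For $\varepsilon=1$ we have $u_e\equiv\delta$, and the proof above is the hybrid argument of \cite{osss}. Together with (\ref{goodp}) it gives $\sigma\delta\sqrt T\ge1/8$, which corresponds to the exponent $4/3$. No better exponent follows from the smallness of $\delta$ alone: Benjamini, Schramm and Wilson \cite{bsw} constructed balanced monotone functions of $N$ fair bits which can be computed by reading each bit with probability $O(N^{-1/3}\ln N)$. We are going to show that for graphs $u_e$ stays of order $\delta$, up to logarithms, even when $\varepsilon$ is a small negative power of $n$. The factor $\varepsilon$ in (\ref{noisy}) is then a net gain.
\end{remark}

{\bf 4. What a test learns about a symmetric function. Polynomials of low degree.}
Here we show that only stars matter in what a test observes of a symmetric polynomial of low degree. The reason is that one row splits the other vertices into just two large classes, so it cannot point to a particular pair elsewhere in the graph.

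Assumptions 1 and 3 are in force throughout the section, and
$$r=\lceil n^{1/50}\rceil,\qquad \Lambda=n^{1/200}/p .$$
The first lemma will allow us to estimate one of many martingales, chosen after their values have been seen.

\begin{lemma}\label{mart}
Let $\xi_s$, $1\le s\le T$, be bounded $\mathscr F_{s-1}$-measurable random elements of a Hilbert space, and let
$$M_t=\sum_{s\le t}\chi_{e_s}(X)\xi_s,\qquad V_t=\sum_{s\le t}\|\xi_s\|^2 .$$
Then there is a random variable $Z\ge0$ with $EZ\le Cn^{-20}EV_T$ such that $\|M_t\|^2\le\Lambda V_t+Z$ for all $t$.
\end{lemma}

{ P r o o f.} Let $m=5000$ and $Z=\max_t\|M_t\|^{2m}(\Lambda V_t)^{1-m}$, where terms with $V_t=0$ are taken to be zero. If $\|M_t\|^2>\Lambda V_t$, then $\|M_t\|^2\le Z$.

For $j\in\mathbb Z$ let $\tau_j=\max\{t:V_t\le2^j\}$. This is a stopping time, since $V_{t+1}$ is $\mathscr F_t$-measurable. By the inequalities of Doob and Burkholder (see \cite{burk}), the $2m$-th moment of the maximal norm of a Hilbert-valued martingale is at most a constant, depending on $m$ only, times the $m$-th moment of the sum of the squared norms of its differences. As $\chi_e^2\le1/p$, this gives
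$$E\max_{t\le\tau_j}\|M_t\|^{2m}\le Cp^{-m}E\min\{V_T,2^j\}^m .$$
Grouping the times $t$ according to $2^{j-1}<V_t\le2^j$, we get
$$EZ\le C\Lambda^{1-m}p^{-m}E\sum_{j\in\mathbb Z}2^{j(1-m)}\min\{V_T,2^j\}^m\le C\Lambda^{1-m}p^{-m}EV_T .$$
Finally, $\Lambda^{1-m}p^{-m}=n^{-(m-1)/200}/p\le n^{-20}$. $\Box$

The second lemma says that a test cannot concentrate its observations on vertices of unusual degree.

\begin{lemma}\label{row}
Let $\ln n\le L\le n^{1/10}$, and let $w=w(D_z)$ satisfy $0\le w\le e^L$ and $Ew\le1$. Then $W=\max_tE(w|\mathscr F_t)$ satisfies
$$EW\le n\quad\mbox{and}\quad E\,WT_z\le CL^3\delta n .$$
\end{lemma}

{ P r o o f.} Let $\nu=n-1$. List the entries of the row of $z$ in the order in which they are observed, followed by the unobserved ones in a fixed order. This is a sequence of $\nu$ independent Bernoulli variables. Let $S_i$ be its partial sums, so that $S_\nu=D_z$. The martingale $E(w|\mathscr F_t)$ takes its values among the $n$ variables $E(w|S_i)$, $0\le i\le\nu$. Hence $EW\le nEw\le n$.

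Let $i_0=\lfloor n/L^2\rfloor$. Then $i_0\le\nu/2$ and $i_0p\ge9L$. By the maximal form of Chernoff's inequality,
\begin{equation}\label{chern}
P\Big(\max_{i\le l}|S_i-ip|>3\sqrt{Llp}\Big)\le2e^{-3L}\quad\mbox{for }l=i_0\mbox{ and }l=\nu .
\end{equation}
The part of $w$ supported on $|D_z-\nu p|>3\sqrt{L\nu p}$ has mean at most $2e^{-2L}$, so it contributes at most $2n^2e^{-2L}\le2$ to $EWT_z$. We may therefore suppose that this part vanishes.

Let $|j-\nu p|\le3\sqrt{L\nu p}$, $p'=j/\nu$, $i\le i_0$ and $|s-ip|\le3\sqrt{Li_0p}$. Write $P'$ for the law of $\nu$ independent Bernoulli variables with parameter $p'$. The conditional law given $S_\nu$ does not depend on the parameter, so
$$P(S_i=s\,|\,S_\nu=j)=P'(S_i=s)\,\frac{P'(S_\nu-S_i=j-s)}{P'(S_\nu=j)}\le CP'(S_i=s).$$
Here we used that the denominator is of exact order $(\nu p'(1-p'))^{-1/2}$, while the numerator is at most of this order. Next, by $\ln y\le y-1$,
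$$\frac{P'(S_i=s)}{P(S_i=s)}\le\exp\frac{(p'-p)(s-ip)}{\sigma^2}\le\exp\big(18L\sqrt{i_0/\nu}\big)\le C .$$
Consequently, for an absolute constant $C_1\ge1$,
$$E(w\,|\,S_i=s)=\sum_jw(j)P(S_\nu=j)\frac{P(S_i=s\,|\,S_\nu=j)}{P(S_i=s)}\le C_1 .$$

Let $\Omega_0$ be the complement of the event in (\ref{chern}) with $l=i_0$. We split $EWT_z$ into three parts. Outside $\Omega_0$ the contribution is at most $2ne^{-2L}\le2$. On $\Omega_0\cap\{T_z<i_0\}$ we have $W\le C_1$, and the contribution is at most $C_1\delta n$.

The remaining event $\Omega_0\cap\{T_z\ge i_0\}$ has probability at most $\delta n/i_0\le C\delta L^2$. It is determined at the time $\tau$ of the $i_0$-th observation in the row, and on it the martingale does not exceed $C_1$ up to that time. By the maximal inequality, $P(W>y\,|\,\mathscr F_\tau)\le C_1/y$ on this event. As $W\le e^L$, we get $E(W|\mathscr F_\tau)\le C_1(1+L)$ there. So the third part is at most $CL^3\delta n$. $\Box$

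Let us call a function $G$ with values in a Euclidean space {\em symmetric} if for every permutation $\pi$ of the vertices there is a linear isometry $U_\pi$ such that $G(\pi x)=U_\pi G(x)$ for all $x$. In this case
\begin{equation}\label{equiv}
|\partial_{\pi J}G(\pi x)|=|\partial_JG(x)| .
\end{equation}
For a set $J$ of pairs, let $v(J)$ be the number of vertices it covers. Let $\mathscr J_z$ be the family of all $J$ which cover $z$ and satisfy $|J|\le3$ and $v(J)\le4$.

\begin{lemma}\label{twin}
Let $G$ be symmetric, of degree at most $r$, with $\|G\|=1$. For every vertex $z$ there is a function $w=w(D_z)$ with $0\le w\le n^{4r}$ and $Ew\le1$ such that
$$E\big(|\partial_JG|^2\,\big|\,X^z\big)\le Cr^3p^{-3}n^{-v(J)}\,w\quad\mbox{for all }J\in\mathscr J_z .$$
\end{lemma}

{ P r o o f.} Denote the left-hand side by $\Gamma_J$, and let $\Gamma=\sum_{J\in\mathscr J_z}\Gamma_J$. By (\ref{equiv}), $\Gamma$ is a function of $D_z$. Since $\sum_{1\le|J|\le3}\|\partial_JG\|^2\le r^3$, symmetry gives $E\Gamma\le4r^3/n$. By (\ref{sup}), $\Gamma\le n^{3r}E\Gamma$.

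Let $\Omega_1$ be the event that $z$ has fewer than $pn/2$ neighbours or fewer than $pn/2$ non-neighbours. By Chernoff's inequality, $P(\Omega_1)\le n^{-4r}$. If $\pi$ fixes $z$ and preserves its set of neighbours, then $\Gamma_{\pi J}=\Gamma_J$, by (\ref{equiv}). Outside $\Omega_1$ these permutations produce at least $(pn)^{v(J)-1}/C$ different sets $\pi J$, so that $\Gamma_J\le C(pn)^{1-v(J)}\Gamma$. On $\Omega_1$ we simply use $\Gamma_J\le\Gamma$. Thus
$$w=\frac{n\Gamma}{8r^3}\,\big(1+n^3{\bf 1}_{\Omega_1}\big)$$
has all the required properties. $\Box$

We now classify the terms of a polynomial $H$ by the part of them which has been observed. For a family $\mathscr A$ of sets of pairs, let
$$H_t^{\mathscr A}=\sum_{S:\ S\cap Q_t\in\mathscr A}\hat H(S)\,\chi_{S\cap Q_t}(X)\,\chi_{S\setminus Q_t}.$$
This is an $\mathscr F_t$-measurable random polynomial in the unobserved coordinates, and its norm $\|H_t^{\mathscr A}\|$ is a random variable. We write $H_t$ if $\mathscr A$ contains all sets, $H_t^z$ if $\mathscr A$ consists of the subsets of $\mathscr E_z$, and $H_t^0$ if $\mathscr A=\{\emptyset\}$. Then
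\begin{equation}\label{jensen}
\|H_t\|^2=E(|H|^2\,|\,\mathscr F_t),\quad \|H_t^z\|^2\le E\big(E(|H|^2\,|\,X^z)\,\big|\,\mathscr F_t\big),\quad \|H_t^0\|\le\|H\| .
\end{equation}
The second relation is Jensen's inequality: $H_t^z$ is obtained by substituting the observations in $Q_t\cap\mathscr E_z$ and averaging over $Q_t\setminus\mathscr E_z$.

Suppose that $\emptyset\notin\mathscr A$, and put $\mathscr A/e=\{B:\ e\notin B,\ B\cup\{e\}\in\mathscr A\}$. Grouping the sets $S$ by their last observed element, we get
\begin{equation}\label{last}
H_t^{\mathscr A}=\Pi_{Q_t}\sum_{s\le t}\chi_{e_s}(X)\,(\partial_{e_s}H)_{s-1}^{\mathscr A/e_s}.
\end{equation}
The projection acts here on the free variables only. It does not increase the norm, so Lemma \ref{mart} can be used to bound $\|H_t^{\mathscr A}\|^2$.

Let $\mathscr N$ be the family of all sets which are not stars, and let $\mathscr A(e)$ be the family of stars $B$ such that $B\cup\{e\}\in\mathscr N$. The following lemma plays the role of Wald's identity.

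\begin{lemma}\label{wald}
If $G$ has degree at most $r$, then $E\|G_T^{\mathscr N}\|^2\le r\Phi$, where
$$\Phi=E\sum_{t=1}^T\big\|(\partial_{e_t}G)_{t-1}^{\mathscr A(e_t)}\big\|^2 .$$
\end{lemma}

{ P r o o f.} If $S\cap Q_t$ is not a star, list its elements in the order of observation, and find the first element at which the list ceases to be a star. Let $\psi_t^i$ be the sum of those terms of $G_t^{\mathscr N}$ for which exactly $i$ elements follow this one. Then $G_t^{\mathscr N}=\sum_{i=0}^{r-1}\psi_t^i$ and $\psi_t^{r-1}=0$. With $e=e_t$,
$$\psi_t^i=\Pi_{\{e\}}\psi_{t-1}^i+\chi_e(X)\zeta_t^i,$$
where $\zeta_t^0=(\partial_eG)_{t-1}^{\mathscr A(e)}$ and $\zeta_t^i=\partial_e\psi_{t-1}^{i-1}$ for $i\ge1$. Since $\|\Pi_{\{e\}}\psi\|^2=\|\psi\|^2-\|\partial_e\psi\|^2$, it follows that
$$E\big(\|\psi_t^i\|^2\,\big|\,\mathscr F_{t-1}\big)=\|\psi_{t-1}^i\|^2-\|\zeta_t^{i+1}\|^2+\|\zeta_t^i\|^2 .$$
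Summation over $i$ and $t$ gives $\sum_iE\|\psi_T^i\|^2=\Phi$. The Cauchy--Schwarz inequality completes the proof. $\Box$

\begin{theorem}\label{nonstar}
Let Assumptions 1 and 3 hold, and let $G$ be symmetric and of degree at most $r$. Then
$$E\|G_T^{\mathscr N}\|^2\le\delta\|G\|^2 .$$
\end{theorem}

{ P r o o f.} Let $\|G\|=1$. For each $z$ take $w$ from Lemma \ref{twin}, and put $W_z=1+\max_tE(w|\mathscr F_t)$. By (\ref{jensen}), with $K=Cr^3p^{-3}$,
\begin{equation}\label{dom}
\|(\partial_JG)_t^z\|^2\le Kn^{-v(J)}W_z,\qquad \|(\partial_JG)_t^0\|^2\le Kn^{-v(J)}W_z
\end{equation}
for all $t$ and all $J\in\mathscr J_z$. By Lemma \ref{row} with $L=4r\ln n$,
\begin{equation}\label{WT}
EW_z\le n+1,\qquad E\sum_zW_zT_z\le Cr^3\delta n^2\ln^3n .
\end{equation}

Apply (\ref{last}) and Lemma \ref{mart} to $(\partial_eG)^{\mathscr A(e)}_t$, for every fixed pair $e$. As no pair is observed twice, we obtain
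\begin{equation}\label{first}
\Phi\le\Lambda\,E\sum_{s<t}\|\xi_s^{e_t}\|^2+\sum_eEZ_e,\qquad \xi_s^e=(\partial_{e_s}\partial_eG)_{s-1}^{\mathscr A(e)/e_s},
\end{equation}
where $Z_e$ is the remainder given by Lemma \ref{mart}. If $e_s=e$, then $\xi_s^e=0$. There are two other cases; in both of them let $H=\partial_{e_s}\partial_eG$.

Suppose first that $e_s=zy$ is disjoint from $e$. Then a set not containing $e_s$ belongs to $\mathscr A(e)/e_s$ exactly when it is contained in $\mathscr E_z$ or in $\mathscr E_y$. Only the empty set is contained in both. So $\xi_s^e=H_{s-1}^z+H_{s-1}^y-H_{s-1}^0$, and (\ref{dom}) gives
$$\|\xi_s^e\|^2\le6Kn^{-4}(W_z+W_y).$$
The terms of this kind contribute at most $6Kn^{-4}T\sum_zW_zT_z$ to the double sum in (\ref{first}).

Suppose now that $e=ab$ and $e_s=za$, where $z\ne b$. Then $\mathscr A(e)/e_s$ consists of the non-empty subsets of $\mathscr E_z\setminus\{e_s\}$, so $\xi_s^e=H_{s-1}^z-H_{s-1}^0$. For every fixed triple $z,a,b$, apply (\ref{last}) and Lemma \ref{mart} to $\partial_{\{za,ab\}}G$ and the family of non-empty subsets of $\mathscr E_z$. Together with (\ref{dom}), this gives
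$$\|\xi_s^e\|^2\le\Lambda KW_z\sum_{y:\ zy\in Q_{s-1}}n^{-v(\{zy,za,ab\})}+Z_{z,a,b}.$$
The set $\{zy,za,ab\}$ covers four vertices if $y\ne b$, and three if $y=b$. Fix $z$, and count the triples $(y,a,b)$ for which $zy$, $za$ and $ab$ all belong to $Q$. There are at most $2TT_z$ of them with $y\ne b$, and at most $\min\{T_z^2,2T\}\le T_z\sqrt{2T}$ with $y=b$. Hence the terms of the second kind contribute at most
$$\Lambda K\big(2Tn^{-4}+\sqrt{2T}\,n^{-3}\big)\sum_zW_zT_z+\sum_{z,a,b}Z_{z,a,b}.$$

Lemma \ref{mart} has been used at most $n^3$ times. Each time $EV_T\le CTK\sum_zEW_z\le n^5$, by (\ref{dom}) and (\ref{WT}). So all the remainders together contribute at most $n^{-10}$ to $\Phi$. Since $2T\le\delta n^2$, we conclude from (\ref{WT}) that
$$\Phi\le C\Lambda^2Kr^3\delta^{3/2}\ln^3n .$$
By Lemma \ref{wald},
$$E\|G_T^{\mathscr N}\|^2\le C\delta\cdot n^{1/100}\,r^7p^{-5}\delta^{1/2}\ln^3n .$$
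The right-hand side is less than $\delta$ for large $n$, because $\delta^{1/2}\le Cn^{-1/3+1/200}$ and
$$\frac1{100}+\frac7{50}+\frac5{30}-\frac13+\frac1{200}=-\frac7{600}.\qquad\Box$$

\begin{remark}\rm
The Fourier coefficients of higher order of a decision tree were bounded in \cite{tal} and \cite{ssw}, and martingales are used for this purpose, level by level, in \cite{gtw}. Those bounds hold for arbitrary trees. Theorem \ref{nonstar} depends on the symmetry of graphs, which enters through Lemmas \ref{row} and \ref{twin}.
\end{remark}

{\bf 5. What a test learns about a symmetric function. The general case.}
We now pass from polynomials of low degree to the powers of $u_e$, and deduce (\ref{main}). From here on $\varepsilon=n^{-1/60}$, unless stated otherwise, and $r$ is as in Section 4.

The next lemma shows that the same degree $r$ suffices for every fixed power of $u_e$. We estimate the Fourier tail by means of a random subset of the coordinates, as in \cite{lmn}.

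\begin{lemma}\label{power}
Let Assumption 3 hold, and let $k$ and $\kappa$ be fixed natural numbers. If $g_e$ is the sum of the terms of $u_e^k$ of degree less than $r$, then $\|u_e^k-g_e\|\le Cn^{-\kappa}$.
\end{lemma}

{ P r o o f.} Write $u=u_e$. Let $U$ be a random set, independent of $X$, which contains each pair independently with probability $\lambda=\varepsilon n^{-1/600}$. Let $u^{(m)}$ be the sum of the terms of $u$ with $|S\cap U|\le m$. We have $P(|S\cap U|>m)\le(\lambda|S|)^m/m!$. So, by (\ref{ue}),
$$E\|u-u^{(m)}\|^2\le\max_{j\ge0}e^{-2\varepsilon j}\frac{(\lambda j)^m}{m!}\le\Big(\frac\lambda{2\varepsilon}\Big)^m\le n^{-m/600}.$$
When the coordinates outside $U$ are fixed, $u^{(m)}$ is the part of degree at most $m$ of a function with values in $[0,1]$. Hence $|u^{(m)}|\le n^{2m}$, by (\ref{sup}).

Choose $m_1,\dots,m_k$ successively so that $m_i\ge1200\,(\kappa+2m_1+\dots+2m_{i-1})$. These numbers do not depend on $n$. In the identity
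$$u^k-\prod_{i=1}^ku^{(m_i)}=\sum_{i=1}^ku^{(m_1)}\cdots u^{(m_{i-1})}\,(u-u^{(m_i)})\,u^{k-i}$$
each summand has mean square, over $U$ and $X$, at most $n^{-2\kappa}$. The product on the left has degree at most $M=m_1+\dots+m_k$ in the coordinates from $U$. Therefore
$$\sum_S\widehat{u^k}(S)^2\,P(|S\cap U|>M)\le k^2n^{-2\kappa}.$$
If $|S|\ge r$, the probability here is at least $1/2$, because $\lambda r\ge n^{1/600}\to\infty$. $\Box$

\begin{theorem}\label{moments}
Let Assumptions 1 and 3 hold. Then, for every fixed natural $k$ and every pair $e$,
$$\big(Eu_e^{2k+1}\big)^{1/(2k+1)}\le C\delta\ln^3n .$$
\end{theorem}

{ P r o o f.} In this proof $Q$, $T_z$ and $\mathscr F_t$ refer to the perturbed test. Let $\kappa=2k+1$, and take $g_e$ from Lemma \ref{power}. Then
\begin{equation}\label{close}
E|g_e^2-u_e^{2k}|\le Cn^{-\kappa}.
\end{equation}
Like $u_e$, the function $g_e$ does not depend on $x_e$, and $g_{\pi e}(\pi x)=g_e(x)$. So the function $G$ with values in $\mathbb R^{\mathscr E}$ and components $G_e=\chi_eg_e$ is symmetric and has degree at most $r$. Also, $\|G\|^2=N\|g_e\|^2$. All the components play the same role, so Theorem \ref{nonstar} gives
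\begin{equation}\label{comp}
E\|(G_e)_T^{\mathscr N}\|^2\le\delta\|g_e\|^2 .
\end{equation}

Let $e=ab$. Since $E\chi_e^2=1$,
$$Eu_eg_e^2=E\,{\bf 1}_{\{e\in Q\}}G_e^2=E\,{\bf 1}_{\{e\in Q\}}\|(G_e)_T\|^2 .$$
Every term of $G_e$ contains $e$, and a star containing $e$ lies in $\mathscr E_a$ or in $\mathscr E_b$. Thus, if $e\in Q$,
$$(G_e)_T=(G_e)_T^a+(G_e)_T^b-\chi_e(X)\,\Pi_Qg_e+(G_e)_T^{\mathscr N}.$$
For the first term, (\ref{jensen}) gives
$$E\,{\bf 1}_{\{e\in Q\}}\|(G_e)_T^a\|^2\le E\big(u_e\,E(G_e^2|X^a)\big)=E\big(g_e^2\,E(u_e|X^a)\big).$$
The second term has the same bound, by symmetry. For the third term the corresponding expectation is at most $\delta\|g_e\|^2$, and for the fourth we have (\ref{comp}). Consequently,
\begin{equation}\label{key}
Eu_eg_e^2\le8E\big(g_e^2\,E(u_e|X^a)\big)+8\delta\|g_e\|^2 .
\end{equation}

It remains to estimate $E(u_e|X^a)$. Let $j=D_a-X_e$. The conditional expectation does not depend on $X_e$, so we may evaluate it at $X_e=0$. Then $b$ is one of $n-1-j$ interchangeable non-neighbours of $a$, whence
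$$E(u_e|X^a)\le\frac{E(T_a\,|\,D_a=j)}{n-1-j}.$$
Suppose that $P(D_a=j)\ge n^{-\kappa-1}$. Then $j\le3n/4$. Lemma \ref{row}, with $w={\bf 1}_{\{D_a=j\}}/P(D_a=j)$ and $L=(\kappa+1)\ln n$, gives
$$E(T_a\,|\,D_a=j)=E\,wT_a\le E\,WT_a\le C\delta n\ln^3n .$$
The other values of $j$ have total probability at most $2n^{-\kappa}$, since $P(D_a-X_e=j)\le2P(D_a=j)$. Recalling that $0\le u_e\le1$, we obtain from (\ref{close}) and (\ref{key})
$$Eu_e^{2k+1}\le C\delta\ln^3n\;Eu_e^{2k}+Cn^{-\kappa}.$$
Let $y=(Eu_e^{2k+1})^{1/(2k+1)}$. Then $Eu_e^{2k}\le y^{2k}$. Also $y\ge\delta\ge1/n$, so that $n^{-\kappa}\le\delta y^{2k}$. Dividing by $y^{2k}$ we get the assertion. $\Box$

We can now prove the bound announced in the Introduction.

\begin{theorem}\label{final}
There is an absolute constant $c>0$ such that $R(f)\ge c\,n^{4/3+1/100}$ for every monotone graph property $f$ on $n$ vertices.
\end{theorem}

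{ P r o o f.} Since $R(f)\ge1$, it suffices to consider large $n$. The majority decision of a fixed number $C_0$ of independent repetitions reduces the error probability from $1/3$ to $1/100$. Suppose that $C_0R(f)\le\lfloor n^{4/3+1/100}\rfloor$. After adding superfluous observations and relabelling the vertices at random, we have a test which satisfies Assumptions 1 and 2.

Take $p$ from Corollary \ref{window}. We may suppose that $p\le1/2$. Otherwise, replace $f(x)$ by $1-f(1-x)$ and $p$ by $1-p$, and complement the observations and the decision of the test. Note that $\delta\sqrt T\le Cn^{3/200}$.

Let first $p<n^{-1/30}$. By Theorem \ref{hybrid} with $\varepsilon=1$, and by (\ref{goodp}),
$$1/8\le\sigma\delta\sqrt T\le Cn^{-1/60+3/200}=Cn^{-1/600},$$
which is false for large $n$.

Let now Assumption 3 hold, and let $\varepsilon=n^{-1/60}$ and $m=2001$. By symmetry and (\ref{goodp}), $EI_e\le\sqrt T/(\sigma N)$ for every $e$. H\"older's inequality and Theorem \ref{moments} give
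$$\sum_eEI_eu_e\le N\Big(\frac{\sqrt T}{\sigma N}\Big)^{1-1/m}C\delta\ln^3n\le C\,\frac{\sqrt T}\sigma\,n^{2/m}\,\delta\ln^3n .$$
As $\varepsilon\ge20\sqrt\delta$, Theorem \ref{hybrid} applies, and
$$1/8\le C\varepsilon\delta\sqrt T\,n^{2/m}\ln^3n\le Cn^{-1/600+2/2001}\ln^3n .$$
This is again false for large $n$. Hence $C_0R(f)>\lfloor n^{4/3+1/100}\rfloor$. $\Box$
\vspace{5mm}

{\bf 6. Two particular cases.}
Let us first allow the test to stop at a random time, and measure its cost by the average sample number. Tests which never err, to which the bounds of \cite{yao}, \cite{king}, \cite{hajnal} and \cite{ck} refer, correspond to $\alpha=0$ in the following statement.

\begin{corollary}
For every $\alpha<1/2$ there is $c_\alpha>0$ with the following property. If a sequential test decides a monotone graph property with error probability at most $\alpha$ on every graph, then on some graph its average sample number is at least $c_\alpha n^{4/3+1/100}$.
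\end{corollary}

{ P r o o f.} Let $\bar T$ be the largest average sample number, and let $\eta=(1/2-\alpha)/2$. Interrupt the test, with an arbitrary decision, when it asks for more than $\bar T/\eta$ observations. By Markov's inequality the error probability is then at most $1/2-\eta$. A number of repetitions depending only on $\eta$ reduces it to $1/3$, and Theorem \ref{final} applies. $\Box$

The second case is that of a test which only searches for pairs and has no property to decide. Theorem \ref{moments} makes no use of $f$, so it covers this case as well. Let Assumptions 1 and 3 hold, and fix $\gamma>0$. Markov's inequality with $2k+1>2/\gamma$ gives
$$P\big(\max_eu_e(X)>n^\gamma\delta\big)\le CN\big(n^{-\gamma}\ln^3n\big)^{2k+1}\to0 .$$
Thus, on a typical dense graph, a test whose observations are resampled at the rate $n^{-1/60}$ has almost no better chance of reaching any particular pair than a test which chooses its pairs blindly.

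\begin{thebibliography}{99}
\bibitem{bsw} I.~Benjamini, O.~Schramm, D.~B.~Wilson. Balanced Boolean functions that can be evaluated so that every input bit is unlikely to be read. {\em Proc. 37th STOC}, 2005.
\bibitem{burk} D.~L.~Burkholder. Explorations in martingale theory and its applications. {\em Lecture Notes in Math.} 1464, Springer, 1991.
\bibitem{ck} A.~Chakrabarti, S.~Khot. Improved lower bounds on the randomized complexity of graph properties. {\em Random Structures Algorithms} 30 (2007).
\bibitem{fkw} E.~Friedgut, J.~Kahn, A.~Wigderson. Computing graph properties by randomized subcube partitions. {\em Proc. RANDOM}, 2002.
\bibitem{gtw} U.~Girish, A.~Tal, K.~Wu. Fourier growth of parity decision trees. {\em Proc. 36th Computational Complexity Conference}, 2021.
\bibitem{hajnal} P.~Hajnal. An $\Omega(n^{4/3})$ lower bound on the randomized complexity of graph properties. {\em Combinatorica} 11 (1991).
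\bibitem{king} V.~King. An $\Omega(n^{5/4})$ lower bound on the randomized complexity of graph properties. {\em Combinatorica} 11 (1991).
\bibitem{lmn} N.~Linial, Y.~Mansour, N.~Nisan. Constant depth circuits, Fourier transform, and learnability. {\em J. ACM} 40 (1993).
\bibitem{nn} A.~Novikov, P.~Novikov. Locally most powerful sequential tests of a simple hypothesis vs. one-sided alternatives for independent observations. arXiv preprint, April 2010.
\bibitem{osss} R.~O'Donnell, M.~Saks, O.~Schramm, R.~A.~Servedio. Every decision tree has an influential variable. {\em Proc. 46th FOCS}, 2005.
\bibitem{os} R.~O'Donnell, R.~A.~Servedio. Learning monotone decision trees in polynomial time. {\em SIAM J. Comput.} 37 (2007).
\bibitem{rv} R.~L.~Rivest, J.~Vuillemin. On recognizing graph properties from adjacency matrices. {\em Theoret. Comput. Sci.} 3 (1976).
\bibitem{ss} O.~Schramm, J.~E.~Steif. Quantitative noise sensitivity and exceptional times for percolation. {\em Ann. of Math.} 171 (2010).
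\bibitem{ssw} A.~A.~Sherstov, A.~A.~Storozhenko, P.~Wu. An optimal separation of randomized and quantum query complexity. {\em Proc. 53rd STOC}, 2021.
\bibitem{tal} A.~Tal. Towards optimal separations between quantum and randomized query complexities. {\em Proc. 61st FOCS}, 2020.
\bibitem{yao} A.~C.-C.~Yao. Lower bounds to randomized algorithms for graph properties. {\em J. Comput. System Sci.} 42 (1991).
\end{thebibliography}

\end{document}
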